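\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\A{\mathbf{A}}
\def\P{\mathbf{P}}
\def\G{\mathbf{G}}
\def\E{\mathbf{E}}
\def\X{\mathcal{X}}
\def\Sm{\mathrm{Sm}}
\def\Sch{\mathrm{Sch}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\colim}{colim}

\title[Torus actions and the $\A^1$-homotopy type of the Hilbert scheme]{Torus actions, blow-ups, and the $\A^1$-homotopy type of the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

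\begin{abstract}
Suppose that the multiplicative group contracts a quasi-projective scheme $U$ toward a closed subset $Y$. Totaro conjectured that $Y\to U$ is an $\A^1$-homotopy equivalence. In characteristic zero, we prove this whenever $Y$ or $U$ is $\A^1$-connected, with no suspension and with arbitrary singularities. In particular, the Hilbert scheme of points on affine space is $\A^1$-homotopy equivalent to the punctual Hilbert scheme. Without any connectedness assumption, the motivic spaces of $Y$ and $U$ agree on all fields. The main tools are cdh descent for connected motivic spaces and a Morse lemma for singular varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study actions of the multiplicative group $\G_m$ in unstable motivic homotopy theory. Let $\G_m$ act on a quasi-projective scheme $U$, and let $Y$ be an attracting closed subset whose basin is all of $U$. Totaro conjectured that the inclusion $Y\to U$ is an $\A^1$-homotopy equivalence \cite[Conjecture 2.1]{Totaro}. He proved that it is a homotopy equivalence on complex and on real points, extending a theorem of Hausel and Rodriguez-Villegas \cite{HR}. For $U$ smooth in characteristic zero, he also obtained an $\A^1$-homotopy equivalence after suspending by $\mathbf{S}^{3,1}$ \cite[Theorems 2.2, 6.1, 9.1]{Totaro}.

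Here we prove the unsuspended statement in characteristic zero, for any singularities, provided that $Y$ or $U$ is $\A^1$-connected. In general, we show that $Y$ and $U$ have the same $\A^1$-connected components over each field and the same $\A^1$-homotopy sheaves at each base point defined over a field (Theorem \ref{main}). Some connectedness assumption is needed for the first statement (Example \ref{elliptic}).

The motivating example is the Hilbert scheme $\Hilb_d(\A^n)$ of $d$ points on affine space. Its $\A^1$-homotopy type is known in the limit $n\to\infty$ \cite{HJNTY}. For finite $n$, Totaro showed that its space of complex points is homotopy equivalent to that of the punctual Hilbert scheme $\Hilb_d(\A^n,0)$. He left open, over every field, whether the two are $\A^1$-homotopy equivalent. We show that they are, for all $n$ and $d$, over every field of characteristic zero (Corollary \ref{hilb}).

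The proof has two ingredients. First, Morel and Voevodsky showed that the square associated to a smooth blow-up becomes a homotopy pushout after one suspension \cite[Section 3, Remark 2.30]{MV}. This is the source of the suspension in Voevodsky's comparison of the Nisnevich and cdh homotopy categories \cite[Theorem 4.2]{V2}. We show that no suspension is needed when mapping into a connected motivic space (Theorem \ref{descent}). Second, we prove an analog of the handle decomposition of Morse theory (Theorem \ref{morse}). It can be seen as an unstable counterpart of Braden's hyperbolic localization theorem \cite{Braden, DG}, although we do not use that result. Both proofs adapt Gabber's method of moving a problem to the affine line over a smaller base \cite{CHK}.

In characteristic $p$ our result is weaker. Over a perfect field, $Y\to U$ is a stable equivalence after inverting $p$ (Theorem \ref{charp}), and this fails over every imperfect field (Example \ref{imperfect}). We do not prove the unstable statement for the Hilbert scheme in characteristic $p$, except under an assumption of resolution of singularities (Remark \ref{conditional}).

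\section{Main results}

Let $k$ be a field and $T=\G_m$. By a \emph{$T$-scheme} we mean a $k$-scheme with an action of $T$ that has an equivariant locally closed embedding in the projective space of a representation. Affine schemes of finite type with a $T$-action are examples, as are normal quasi-projective ones \cite{Sumihiro}. For a $T$-scheme $X$, define subsets
$$X^+=\{x: \lim_{t\to 0}tx \text{ exists in }X\},\qquad X^-=\{x: \lim_{t\to \infty}tx \text{ exists in }X\}.$$
If $X$ is affine, these are closed. They are cut out by the functions of negative degree and of positive degree, respectively.

We regard any scheme of finite type over $k$ as a presheaf on the category $\Sm_k$ of smooth schemes. This presheaf depends only on the reduced scheme. Write $L$ for the motivic localization functor.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero. Let $U$ be a $T$-scheme with $U^+=U$, and let $Y$ be a $T$-invariant closed subset of $U$ that contains $U^-$.
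\begin{enumerate}
\item If $Y$ or $U$ is $\A^1$-connected, then $Y\to U$ is an $\A^1$-homotopy equivalence.
\item In any case, for every finitely generated field $K$ over $k$, the map $(LY)(K)\to (LU)(K)$ is a homotopy equivalence. For $y\in Y(K)$ and $i\geq 1$, the map of sheaves $\pi_i^{\A^1}(Y_K,y)\to\pi_i^{\A^1}(U_K,y)$ is an isomorphism.
\end{enumerate}
\end{theorem}

This covers the situation of Totaro's conjecture. There $X$ is a projective $T$-scheme, $Y$ is an invariant closed subset that contains every $x$ with $\lim_{t\to\infty}tx\in Y$, and $Y^T$ is open in $X^T$. The set $U$ of points with $\lim_{t\to 0}tx\in Y$ is then open and contains $Y$ \cite[Lemma 4.1]{Totaro}. Clearly $U^+=U$. All fixed points of $U$ lie in $Y$, and so $U^-\subset Y$. Note that Theorem \ref{main} does not require $Y$ to be proper.

\begin{corollary}\label{hilb}
Over a field of characteristic zero, the inclusion $\Hilb_d(\A^n,0)\to\Hilb_d(\A^n)$ is an $\A^1$-homotopy equivalence for all $n\geq 1$ and $d\geq 0$.
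\end{corollary}

\begin{proof}
Scaling on $\A^n$ puts us in the situation just described, with $X=\Hilb_d(\P^n)$ \cite[proof of Corollary 2.3]{Totaro}. Both Hilbert schemes are $\A^1$-connected over any infinite field \cite[Theorems 7.1 and 7.3]{Totaro}.
\end{proof}

\begin{corollary}\label{rational}
In characteristic zero, Totaro's conjecture holds whenever $U$ is a smooth stably rational variety.
\end{corollary}

The proof of Corollary \ref{rational} is at the end of Section \ref{sec:fields}.

A \emph{motivic space} is an $\A^1$-invariant Nisnevich sheaf of spaces on $\Sm_k$. It is \emph{connected} if its sheaf $\pi_0$ is a point. Call a map of presheaves $\X'\to\X$ a \emph{c-equivalence} if $\Map(\X,E)\to\Map(\X',E)$ is an equivalence for every connected motivic space $E$. This class contains the $\A^1$-homotopy equivalences, has the two-out-of-three property, and is closed under homotopy colimits and cobase change. By the Yoneda lemma, a c-equivalence between $\A^1$-connected presheaves is an $\A^1$-homotopy equivalence.

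For subschemes $A$ and $B$ of a scheme, $A\cup B$ will denote the union of the corresponding subpresheaves. This is the homotopy pushout of $A\leftarrow A\cap B\to B$.

\begin{theorem}\label{morse}
Let $k$ have characteristic zero. Let $X$ be a $T$-scheme such that $X^+$ is closed, and let $Y$ be an invariant closed subset containing $X^-$. Then the inclusion
$$j(X,Y)\colon (X-X^+)\cup Y\to X$$
is a c-equivalence.
\end{theorem}

For $X$ affine and $Y=X^-$, this says that, as seen by connected motivic spaces, $X$ is obtained from $X-X^+$ by attaching the ``handle'' $X^-$ along $X^--X^T$.

\section{Connected motivic spaces}\label{sec:connected}

Until the end of Section \ref{sec:fields}, $k$ has characteristic zero unless we say otherwise. Let $\Sch_k$ be the category of separated schemes of finite type over $k$. We use resolution of singularities in the following two forms \cite[Chapter 3]{Kollar}.
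\begin{itemize}
\item[(R1)] Every reduced $X\in\Sch_k$ admits a projective birational morphism from a smooth scheme. It can be chosen equivariant if $T$ acts on $X$.
\item[(R2)] Let $S$ be smooth, and let $S'\to S$ be proper and an isomorphism outside a nowhere dense closed set $Z$. Then some composite of blow-ups of $S$, with smooth centers lying over $Z$, factors through $S'$.
\end{itemize}

For a motivic space $E$ and a presheaf $\X$, write $E(\X)=\Map(\X,E)$. In particular $E(X)$ is defined for $X\in\Sch_k$. It is $\A^1$-invariant and satisfies Nisnevich descent, because a Nisnevich square pulls back to a Nisnevich square over any smooth scheme. We extend $E$ to cofiltered limits of such schemes, with affine transition maps, by taking the colimit. Both properties persist. If $E$ is connected, we choose a base point in $E(k)$. A map to a pointed space is \emph{null} if it is homotopic to the constant map at the base point.

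The first lemma is due to Morel; compare \cite[Lemma 6.1.3]{Morel}. We recall the proof, as it is the model for what follows.

\begin{lemma}\label{generic}
Let $E$ be a pointed motivic space over an infinite field, and let $S$ be smooth. A map $\varphi\colon S\to E$ that is null on a dense open set is Zariski locally null. Hence $E$ is connected if and only if $E(K)$ is connected for all function fields $K$ of smooth varieties. In that case $E(O)$ is connected for every local ring $O$ of a smooth scheme.
\end{lemma}

\begin{proof}
Let $\varphi$ be null outside a nowhere dense closed set $W$. Apply Gabber's presentation lemma \cite[Theorem 3.1.1]{CHK}. After shrinking $S$ around a given point, there is an \'etale map $S\to\A^1_V$, with $V$ smooth, that identifies $W$ with a closed subscheme of $\A^1_V$ which is finite over $V$ and has inverse image $W$. By Nisnevich descent, $\varphi$ and the constant map on $\P^1_V-W$ glue to a map $\P^1_V\to E$. This is null on the section $\infty$. By $\A^1$-invariance it is null on $\P^1_V-0$, hence on the section $1$, hence on $\A^1_V$.
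\end{proof}

We also need a henselian version of this gluing.

\begin{lemma}\label{shrink}
Let $V$ be a henselian local scheme with closed point $s$, and let $e\colon X\to\A^1_V$ be \'etale with $X$ affine. Let $W\subset X$ be the zero scheme of a function, with $W_s$ finite. Suppose that each $w\in W_s$ is the only point over $e(w)$ and has the same residue field as $e(w)$. Then there is a quasi-compact open $X'\supset X_s$ such that $e$ identifies $W'=W\cap X'$ with a closed subscheme of $\A^1_V$ whose inverse image in $X'$ is $W'$. Thus $X'$ and $\A^1_V-e(W')$ form a Nisnevich square over $\A^1_V$.
\end{lemma}

\begin{proof}
Since $V$ is henselian, $W=W'\sqcup W''$ with $W'$ finite over $V$ and $W''_s$ empty. The map $W'\to\A^1_V$ is a closed immersion on the closed fiber, and hence a closed immersion by Nakayama's lemma. The separated \'etale map $e^{-1}(e(W'))\to e(W')$ has a section, and so its source is $W'\sqcup W'''$. By assumption $W'''_s$ is empty. Take $X'=X-(W''\cup W''')$.
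\end{proof}

\section{Descent for blow-ups}

For a smooth closed subscheme $Z$ of a smooth scheme $S$, let $B$ be the blow-up and $D$ the exceptional divisor. Write $F(S,Z)$ for the pushout of presheaves $B\sqcup_D Z$. The cofiber of $F(S,Z)\to S$ is $\A^1$-contractible, by \cite[Section 3, Proposition 2.29]{MV}.

\begin{proposition}\label{blowup}
The map $F(S,Z)\to S$ is a c-equivalence.
\end{proposition}

\begin{proof}
Let $E$ be connected. As $S'$ runs over \'etale $S$-schemes, $E(S')\to E(F(S',Z_{S'}))$ is a map of Nisnevich sheaves. So it suffices to show that it is an equivalence on henselian stalks. Thus we can take $S=\Spec\kappa\{x_1,\dots,x_n\}$, the henselization of $\A^n_\kappa$ at the origin for a finitely generated field $\kappa$ over $k$. We can take $Z$ to be a linear subspace, say of codimension $c$. The statements about smooth schemes used below apply to such limits by continuity.

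The fiber of $E(S)\to E(F(S,Z))$ over the constant map is contractible, by the theorem of Morel and Voevodsky just quoted. So it is enough to show that every map $\varphi\colon F(S,Z)\to E$ is null. We use induction on $c$. If $c\leq 1$, then $F(S,Z)=S$ and the claim is clear. Let $c\geq 2$.

Since $\varphi$ is null at the generic point, it is null outside $W=\{g=0\}$ for some nonzero function $g$. Choose a line through the origin that is not contained in $Z$ and on which the leading form of $g$ is nonzero. After a linear change of coordinates, this line is the $x_n$-axis and $Z$ is contained in
$$V=\{x_n=0\}=\Spec\kappa\{x_1,\dots,x_{n-1}\}.$$
Now $S$ is the limit of the affine \'etale neighborhoods of the origin in $\A^1_V$. The map $\varphi$, the function $g$, and the nullhomotopy all come from one such neighborhood. Shrink it so that the closed fiber of $W$ is a single point, the only point over the origin. Then Lemma \ref{shrink} applies. Gluing with the constant map, we find that $\varphi$ is the pullback of a map
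$$\psi\colon F:=F(\A^1_V,Z\times 0)\to E.$$
We show that $\psi$ is null.

Let $B$ and $D$ now denote the blow-up and exceptional divisor for $Z\times 0\subset\A^1_V$. Let $H\cong\A^1_Z$ be the strict transform of $\A^1_Z$ in $B$, and put
$$F^\circ=(B-H)\sqcup_{D-H}Z\subset F.$$
Let $y_1,\dots,y_{c-1}$ be equations for $Z$ in $V$. Then $B$ is a closed subscheme of $\A^1_V\times\P^{c-1}$, on which the homogeneous coordinates are proportional to $(y_1,\dots,y_{c-1},x_n)$. The subscheme $H$ is where the first $c-1$ homogeneous coordinates vanish. Projection to those coordinates makes $B-H$ a line bundle over the blow-up of $V$ along $Z$, and $D-H$ is its restriction to the exceptional divisor. Therefore $F(V,Z)\to F^\circ$ is an $\A^1$-homotopy equivalence. Since $Z$ has codimension $c-1$ in $V$, induction shows that $\psi$ is null on $F^\circ$.

It follows that $\psi$ factors through $F/F^\circ$, which is the cofiber of
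$$D/(D-H)\to B/(B-H).$$
The divisor $D$ meets $H=\A^1_Z$ transversely in $Z\times 0$. By homotopy purity, which is natural for transverse maps of pairs \cite[Section 3.5]{Hoyois6}, this is the map of Thom spaces $\mathrm{Th}(N|_{Z\times 0})\to\mathrm{Th}(N)$, where $N$ is the normal bundle of $H$. That map is an $\A^1$-homotopy equivalence. So $F/F^\circ$ is contractible and $\psi$ is null.
\end{proof}

\begin{theorem}\label{descent}
Let $E$ be a connected motivic space over a field $k$ of characteristic zero. Then $X\mapsto E(X)$ is an $\A^1$-invariant cdh sheaf on $\Sch_k$. Moreover, $E(O)$ is connected for every valuation ring $O$ containing $k$.
\end{theorem}

\begin{proof}
Nisnevich squares and smooth blow-up squares form a complete, bounded, regular cd-structure on $\Sm_k$ \cite[Section 2 and Lemmas 4.3--4.5]{V2}. By Proposition \ref{blowup}, $E$ takes these squares to homotopy cartesian squares. Hence $E$ is a sheaf for the topology that they generate, the scdh topology \cite[Proposition 3.8]{V1}.

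Let $\widetilde X\to X$ be a proper map in $\Sch_k$ that is an isomorphism outside a closed subset $Z$, with inverse image $\widetilde Z$. We have to show that $E$ inverts $\widetilde X\sqcup_{\widetilde Z}Z\to X$. Evaluated on connected smooth schemes, the source is the subpresheaf of $X$ consisting of the maps that either land in $Z$ or lift to $\widetilde X$. Indeed, a map that does not land in $Z$ has at most one lift. So the pullback to any connected smooth $S\to X$ is a sieve on $S$. If $S$ maps into $Z$, this sieve is all of $S$. Otherwise, by (R2), it contains a composite of smooth blow-ups of $S$ together with all of their centers. In both cases it is an scdh covering sieve. Thus our map is an scdh-local equivalence, and $E$ inverts it.

Finally, an element of $E(O)$ comes from a finitely generated subalgebra of $O$. By (R1) and the valuative criterion, the inclusion of that subalgebra factors through a local ring of a smooth variety. Apply Lemma \ref{generic}.
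\end{proof}

\section{The Morse lemma for smooth varieties}

An \'etale neighborhood of a line in a variety is usually not invariant under any homotopy that contracts the line. The next result says that, for maps to connected spaces, we can argue as if it were.

\begin{proposition}\label{line}
Let $S\in\Sch_k$ be affine, with a closed subset $S_0$. Let $e\colon X\to\A^1_S$ be an \'etale map, with $X$ affine, that is an isomorphism over $\A^1_{S_0}$. Put $A=e^{-1}(\A^1_{S_0})$ and $X_0=e^{-1}(0\times S)$. Then $(X-A)\cup X_0\to X$ is a c-equivalence.
\end{proposition}

\begin{proof}
Let $E$ be connected. For an $S$-scheme $V$, write $\alpha(V)$ for the restriction map $E(X_V)\to E((X_0)_V)$. We have to show that the square $\alpha(S)\to\alpha(S-S_0)$ is homotopy cartesian.

By Theorem \ref{descent}, the four corners of this square define cdh sheaves on schemes over $S$. The cdh site of $S$ is hypercomplete and has enough points, given by the henselian valuation rings (see \cite[Theorem B and Section 2.1]{EHIK}). So it suffices to show that $\alpha(V)\to\alpha(V-V_0)$ is cartesian when $V$ is the spectrum of a henselian valuation ring over $S$ and $V_0$ is the inverse image of $S_0$. Writing the ring as a filtered colimit, we can assume that it has finite rank. The nonempty open subsets of $V$ then form a finite chain of spectra of henselian valuation rings. By pasting squares, it suffices to show that
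$$\alpha(V)\to\alpha(V')$$
is cartesian, where $V'=V-s$ and the closed point $s$ of $V$ lies over $S_0$. We now write $X$ for $X_V$, so that $X_s=\A^1_s$. If $V'$ is empty, the claim is $\A^1$-invariance. Suppose it is not.

Fix $\varphi\in E(X_{V'})$. We have to compare the space of extensions of $\varphi$ to $X$ with the space of extensions of $\varphi|_{(X_0)_{V'}}$ to $X_0$.

Let $\eta$ be the generic point of $X_s$. The local ring of $\A^1_V$ at $e(\eta)$ is the ring of the Gauss valuation. The ring $O_{X,\eta}$ is a localization of an \'etale algebra over it, and so it is also a valuation ring. The restriction of $\Spec O_{X,\eta}$ to $V'$ is therefore the spectrum of a valuation ring. By Theorem \ref{descent}, $\varphi$ is null there. Hence there is a function $g$ on $X$, not vanishing at $\eta$, such that $\varphi$ is null on $(X-W)_{V'}$, where $W=\{g=0\}$.

The set $W_s$ is finite, and so Lemma \ref{shrink} gives an open set $X'\supset X_s$ and a Nisnevich square over $\A^1_V$. Restrict that square to $V'$ and glue $\varphi$ with the constant map. We obtain $\psi\in E(\A^1_{V'})$ with the same pullback to $X'_{V'}$ as $\varphi$.

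Both maps $X\leftarrow X'\to\A^1_V$ are \'etale and are isomorphisms over $s$. By Nisnevich excision, the two spaces of extensions do not change when we replace $(X,\varphi)$ by $(\A^1_V,\psi)$. In that case they are equivalent by $\A^1$-invariance.
\end{proof}

\begin{proposition}\label{smooth}
For a smooth affine $T$-scheme $X$, the map $j(X,X^-)$ is a c-equivalence.
\end{proposition}

\begin{proof}
Write $X=\Spec R$, with its grading, and let $Z=X^T$. This is a smooth scheme, closed in $\Spec R_0$. The statement is Zariski local on $\Spec R_0$. Away from $Z$ it is trivial, because $X^+$ is empty there. So we work near a point of $Z$. Any invariant closed set disjoint from $Z$ can be removed by inverting an element of $R_0$.

We first recall the local form of the action, as in \cite{BB}. Let $I$ be the ideal of $Z$. After shrinking, $I/I^2$ has a basis of homogeneous functions $x_1,\dots,x_m$ of positive degree and $y_1,\dots,y_l$ of negative degree. We can also assume that there are $w_1,\dots,w_r\in R_0$ giving \'etale coordinates on $Z$. The map
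$$(x,y,w)\colon X\to\A^m\times\A^l\times\A^r$$
is \'etale along $Z$, and we can assume that it is \'etale everywhere. On $\{y=0\}$, a function of negative degree lies in every power of $I$, and so it vanishes near $Z$. After shrinking again, the functions of negative degree generate the ideal $(y)$. Thus $X^+=\{y=0\}$, and likewise $X^-=\{x=0\}$. The limit map and the functions $x_i$ define a morphism $X^+\to Z\times\A^m$. It is \'etale, it is a closed immersion by the graded Nakayama lemma, and its image contains $Z\times 0$. So it is an isomorphism. These properties are preserved by further shrinking in $\Spec R_0$.

In the affine scheme $X\times_{\A^r}Z$, the locus $\{y=0\}$ is $(Z\times_{\A^r}Z)\times\A^m$. Let $A$ be its open and closed subset given by the diagonal. Choose an affine open set $X'$ that contains $A$ and misses the rest of $\{y=0\}$. Then $X'\to X$ is \'etale and an isomorphism over $X^+$. Also, $X'\to\A^m\times\A^l\times Z$ is \'etale and an isomorphism over $\{y=0\}$.

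Let $X'_i=\{x_{i+1}=\dots=x_m=0\}\subset X'$. Apply Proposition \ref{line} to $X'_i$, with $S=\A^{i-1}\times\A^l\times Z$ and $S_0=\{y=0\}$. It shows that $(X'_i-A)\cup X'_{i-1}\to X'_i$ is a c-equivalence. By cobase change, so is
$$(X'-A)\cup X'_{i-1}\to (X'-A)\cup X'_i.$$
Composing these maps, $(X'-A)\cup X'_0\to X'$ is a c-equivalence. Here $X'_0$ is the inverse image of $X^-$. By Nisnevich excision for $X$ and for $X^-$, the map $j(X,X^-)$ is equivalent to the cobase change of this map along $X'-A\to X-X^+$.
\end{proof}

\section{Proof of Theorem \ref{morse}}

We first reduce to the affine case, by crossing one critical level at a time. The subpresheaf $\X$ in the lemma will be needed in Section \ref{sec:fields}.

\begin{lemma}\label{levels}
Let $X$ and $Y$ be as in Theorem \ref{morse}, and let $\X\subset X$ be a subpresheaf. Suppose that, for every invariant affine open $O\subset X$, the pullback of $j(O,Y\cap O)$ to $\X\cap O$ is a c-equivalence. Then the pullback of $j(X,Y)$ to $\X$ is a c-equivalence.
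\end{lemma}

\begin{proof}
Embed $X$ equivariantly in a projective space on which $t[z_0,\dots,z_N]=[t^{a_0}z_0,\dots,t^{a_N}z_N]$. Let $\overline X$ be the closure. Let $\ell(x)$ be the least weight $a_i$ of a nonzero coordinate of $x$. For an integer $a$, define the open subscheme
$$X_a=X-\{x\in X^+:\ell(x)>a\}.$$
It equals $X-X^+$ for $a\ll 0$ and $X$ for $a\gg 0$. The map $X_{a-1}\cup Y\to X_a\cup Y$ is a cobase change of
$$j_a\colon X_{a-1}\cup(Y\cap X_a)\to X_a,$$
and this remains true after pulling back to $\X$. So it suffices to treat the pullback of $j_a$.

Consider forms $f$ of positive degree and of weight $a\deg f$ that vanish on $\overline X-X$. For such a form, $X_f$ is an invariant affine open set. The form $f$ vanishes at all points with $\ell>a$ and at all fixed points with $\ell\neq a$. If $\ell(x)=a$, then $f(x)$ depends only on the coordinates of weight $a$, and so $x\in X_f$ exactly when $\lim_{t\to 0}tx\in X_f$. It follows that $X_f\subset X_a$ and $(X_f)^+=X_f-X_{a-1}$. Thus $j_a$ restricts over $X_f$ to $j(X_f,Y\cap X_f)$.

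A point $x\in X_a-X_{a-1}$ has a limit $z\in X$ with $\ell(z)=a$. Some eigenform $f$ of positive degree vanishes on $\overline X-X$ and not at $z$. It necessarily has weight $a\deg f$, and then $x\in X_f$. So $X_a$ is covered by $X_{a-1}$ and finitely many sets $X_f$. We have $X_f\cap X_g=X_{fg}$, and $j_a$ is an isomorphism over $X_{a-1}$. The lemma follows by Zariski descent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{morse}]
We use induction on $n=\dim X$, the empty case being trivial.

Suppose first that $X$ is smooth. By Lemma \ref{levels} with $\X=X$, we can assume that $X$ is affine, and then that it is connected. If $Y=X$, there is nothing to prove. Otherwise $\dim Y<n$. We have $Y^+=Y\cap X^+$ and $Y^-=X^-$, and so $j(Y,X^-)$ is a c-equivalence by induction. Its cobase change
$$(X-X^+)\cup X^-\to (X-X^+)\cup Y$$
is then a c-equivalence. The composite with $j(X,Y)$ is a c-equivalence by Proposition \ref{smooth}. Hence so is $j(X,Y)$.

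In general we can assume that $X$ is reduced. Let $\pi\colon\widetilde X\to X$ be an equivariant resolution. It is an isomorphism outside an invariant closed set $N$ such that $N$ and $\widetilde N=\pi^{-1}(N)$ have dimension less than $n$. Since $\pi$ is proper, $\widetilde X^{\pm}=\pi^{-1}(X^\pm)$, and similarly for $N$ and $\widetilde N$. So the theorem holds for these three $T$-schemes, with the inverse images of $Y$. The pullback of the abstract blow-up square to each of $X$, $X-X^+$, $Y$ and $Y-X^+$ is an abstract blow-up square. By Theorem \ref{descent}, the theorem holds for $X$.
\end{proof}

\section{Broken trajectories and the proof of Theorem \ref{main}}\label{sec:fields}

Let $U$ and $Y$ be as in Theorem \ref{main}. Write $\lambda(x)=\lim_{t\to 0}tx$ for a field-valued point $x$ of $U$. It lies in $U^T\subset Y$. Let $\overline U$ be the closure of $U$ in an equivariant projective embedding.

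The next lemma is a form of Totaro's Newton polygon argument \cite[Proposition 3.1]{Totaro}. It holds in any characteristic.

\begin{lemma}\label{broken}
Let $R$ be a discrete valuation ring over $k$, with fraction field $K$ and residue field $\kappa$. Let $x\in U(R)$.
\begin{enumerate}
\item The point $\lambda(x_K)$ extends to $z\in Y(R)$. The points $z_\kappa$ and $\lambda(x_\kappa)$ are joined by a chain of maps $\P^1_\kappa\to Y$.
\item For nonzero $g$ in the maximal ideal of $R$, the specialization of $g\cdot x_K$ in $\overline U$ lies in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=[z_0,\dots,z_N]$, with weights $a_i$. Let $v$ be the valuation and $\pi$ a uniformizer. For rational $b\geq 0$, define a $\kappa$-point $x_b$ as follows. Its $i$th coordinate is the leading coefficient of $z_i$ if $v(z_i)+ba_i$ is minimal, and zero otherwise. This is the specialization of $\pi^b\cdot x$, and so it lies in $\overline U$.

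We have $x_0=x_\kappa$. For large $b$, the point $x_b$ is the specialization of $\lambda(x_K)$. As a function of $b$, it is constant on the intervals between finitely many rational numbers. For small $\epsilon>0$,
$$x_{b+\epsilon}=\lim_{t\to 0}tx_b,\qquad x_{b-\epsilon}=\lim_{t\to\infty}tx_b\quad (b>0).$$
In particular $x_\epsilon=\lambda(x_\kappa)\in Y$. Suppose that $b>0$ and $x_{b-\epsilon}\in Y$. Since $\overline U-U$ is closed and invariant, $x_b$ lies in $U$. Hence $x_b\in U^-\subset Y$, and $x_{b+\epsilon}\in Y$. By induction, $x_b\in Y$ for all $b>0$. The completed orbits of these points give the chain in (1). In (2), the specialization lies in the orbit of $x_{v(g)}$.
\end{proof}

We will cut $Y$ and $U$ into $\A^1$-connected pieces, using a map to a sheaf of sets. For a finitely generated field $K$ over $k$, put $\pi(K)=\pi_0((LY)(K))$. A \emph{curve} will mean a smooth connected curve over such a field. For $S\in\Sm_k$, let $P(S)$ be the set of families $p=(p_s\in\pi(k(s)))_{s\in S}$ with the following property: for every $k$-morphism $C\to S$ from a curve, some element of $(LY)(C)$ induces the pullback of $p$ at every point of $C$. Note that $P(k)=\pi(k)$. Evaluation at points gives a map $LY\to P$.

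\begin{lemma}\label{sheaf}
The presheaf $P$ is an $\A^1$-invariant Nisnevich sheaf. The map $Y\to P$ extends to a map $\rho\colon U\to P$, given by $\rho(x)_s=[\lambda(x(s))]$.
\end{lemma}

\begin{proof}
The presheaf of all families $(p_s)$ takes Nisnevich squares to cartesian squares. To see that our condition is local, pull back a Nisnevich square to a curve $C$. We get an open set $C^\circ$ and an \'etale map $C'\to C$ that is an isomorphism over $C-C^\circ$. We can assume that $C^\circ$ is nonempty. Suppose that $p$ is induced by sections of $LY$ on $C^\circ$ and on $C'$. These sections are homotopic at the generic points of $C'$. After removing from $C'$ finitely many closed points lying over $C^\circ$, they are homotopic on $C'\times_C C^\circ$. So they glue to a section on $C$ that induces $p$.

For $p\in P(\A^1_S)$ and $s\in S$, apply the condition to the curve $\A^1_{k(s)}$. Since $LY$ is $\A^1$-invariant, the restriction of $p$ to this curve is pulled back from its origin. So $P$ is $\A^1$-invariant.

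For a curve $x\colon C\to U$, Lemma \ref{broken}(1) extends the limit of the generic point to a map $z\colon C\to Y$. It also gives $[z(c)]=[\lambda(x(c))]$ at every point $c$. So $\rho$ is well defined. For $y\in Y(K)$, the orbit map extends to $\A^1_K\to Y$, and hence $[\lambda(y)]=[y]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $u\in P(k)$. Let $Y_u\subset Y$ and $U_u\subset U$ be the fibers of $\rho$ over $u$, as presheaves. Since $P$ is a motivic space, we have
\begin{equation}\label{fibers}
L(Y_u)=LY\times_P\{u\},\qquad L(U_u)=LU\times_P\{u\}.
\end{equation}
Indeed, base change along $\{u\}\to P$ preserves colimits and Nisnevich-local equivalences. It also preserves the generating $\A^1$-equivalences, because any map $\A^1_S\to P$ factors through $S$. (This is a case of \cite[Proposition 3.15]{Hoyois6}.) We claim that $Y_u\to U_u$ is an $\A^1$-homotopy equivalence.

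First, both sides are $\A^1$-connected. By \eqref{fibers}, $L(Y_u)$ has a $k$-point, and $L(Y_u)(K)$ is a union of components of $(LY)(K)$, all of class $u_K$. So $L(Y_u)(K)$ is connected. Next, every component of $L(U_u)(K)$ contains a point of $U_u(K)$ \cite[Section 2, Corollary 3.22]{MV}. Such a point is joined to a point of $Y(K)$ by its orbit $\A^1_K\to U$. This line lies in $U_u$, since $P$ is $\A^1$-invariant. So $L(U_u)(K)$ is connected too. Lemma \ref{generic} now gives the connectedness of both spaces.

It remains to show that $Y_u\to U_u$ is a c-equivalence. It is the pullback of $j(U,Y)$ to $U_u$, and we check the hypothesis of Lemma \ref{levels}. Let $O=\Spec R$ be an invariant affine open subset of $U$, and let $Q=\Spec R_0$.

Two points $x,x'\in O(K)$ with the same image in $Q(K)$ satisfy $[\lambda(x)]=[\lambda(x')]$. This is clear if they lie in the same geometric orbit. Otherwise their orbit closures in $O$ meet in a fixed point $z$, which is a limit of each of them at $0$ or at $\infty$. In particular $z$ is defined over $K$. If $z$ is the limit of $x$ at $0$, then $z=\lambda(x)$. If it is the limit at $\infty$, then $x\in U^-\subset Y$, and the completed orbit $\P^1_K\to Y$ joins $z$ to $\lambda(x)$. Either way $[\lambda(x)]=[z]$, and likewise for $x'$.

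It follows that $U_u\cap O=O\times_Q\Sigma$, where $\Sigma$ is the image presheaf of $U_u\cap O$ in $Q$. Up to Zariski-local equivalence, $\Sigma$ is a homotopy colimit of smooth affine schemes $S$ over $Q$. For each of these, $O_S=O\times_Q S$ is an affine $T$-scheme, and $(O_S)^\pm$ is the inverse image of $O^\pm$. So the pullback of $j(O,Y\cap O)$ to $O_S$ is $j(O_S,(Y\cap O)_S)$, a c-equivalence by Theorem \ref{morse}. Taking the colimit gives the hypothesis of Lemma \ref{levels}. This proves the claim.

By \eqref{fibers}, the map $(LY)(k)\to(LU)(k)$ is an equivalence over each element of the set $P(k)$. So it is an equivalence. Since $P$ is a sheaf of sets, passing to a fiber does not change the sheaves $\pi_i$ for $i\geq 1$. This proves (2) for $K=k$. Motivic localization commutes with base change to a finitely generated field $K$ \cite[Appendix A]{HoyoisMGL}, and so (2) follows in general by working over $K$.

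By (2) and Lemma \ref{generic}, if one of $Y$ and $U$ is $\A^1$-connected, then both are. The map $Y\to U$ is $j(U,Y)$, a c-equivalence by Theorem \ref{morse}. This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{rational}]
By Bia\l ynicki-Birula \cite{BB}, $U$ has a dense open subset $U'$ that is an affine-space bundle over a component $Z$ of $U^T=Y^T$. The variety $Z$ is smooth, projective and stably rational. Hence it is $\A^1$-connected \cite[Section 2.3]{AM}, and so is $U'$. Choose a base point in $U'(k)$. The map $U\to LU$ is null at the generic point, and so it is Zariski locally null by Lemma \ref{generic}. Since $U(K)\to\pi_0((LU)(K))$ is surjective for all $K$, it follows that $U$ is $\A^1$-connected. Apply Theorem \ref{main}(1).
\end{proof}

\section{Positive characteristic}

\begin{remark}\label{conditional}
The proof of Theorem \ref{morse} uses only that $k$ is infinite and perfect and satisfies (R1) and (R2). Totaro's connectedness theorems hold over every infinite field. So Corollary \ref{hilb} holds over any infinite perfect field that satisfies (R1) and (R2).
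\end{remark}

Without resolution of singularities, we can prove the following.

\begin{theorem}\label{charp}
Let $k$ be a perfect field of characteristic $p>0$. Let $U$ be a $T$-scheme with $U^+=U$, and let $Y$ be an invariant closed subset containing $U^-$. Then $\Sigma^\infty Y_+\to\Sigma^\infty U_+$ is an isomorphism in $SH(k)[1/p]$.
\end{theorem}

\begin{proof}
Let $\E\in SH(k)$ be an object on which $p$ is invertible. For $X\in\Sch_k$, let $\E(X)$ be the spectrum of maps in $SH(X)$ from the unit to the pullback of $\E$. This is an $\A^1$-invariant cdh sheaf \cite[Proposition 3.7]{Cisinski}, and it inverts universal homeomorphisms \cite[Corollary 2.1.5]{EK}.

We first show that $\E(U)\to\E(Y)$ is an equivalence. Let $\Gamma\subset\A^1\times U\times\overline U$ be the closure of the graph of the action. The map $\Gamma\to\A^1\times U$ is proper and is an isomorphism over $T\times U$. Let $C$ be the closed subscheme with components $0\times U$ and $\A^1\times Y$, and let $\Gamma_C$ be its inverse image in $\Gamma$. Every point of $\Gamma$ over $0\in\A^1$ is a specialization of a point of the graph along a discrete valuation ring. By Lemma \ref{broken}(2), the last projection gives a map of pairs $(\Gamma,\Gamma_C)\to(U,Y)$. It has a section, given by $t=1$. So the relative theory $\E(U,Y)$ is a retract of $\E(\Gamma,\Gamma_C)$. By cdh descent, the latter is $\E(\A^1\times U,C)$. That is zero, because scaling $\A^1$ contracts both $\A^1\times U$ and $C$ onto $0\times U$.

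It remains to show that $\E(X)$ is the spectrum of maps from $\Sigma^\infty X_+$ to $\E$, even when $X$ is singular. Extend $\E$ to presheaves on $\Sch_k$ by taking colimits to limits. Let $X'$ be the left Kan extension to $\Sch_k$ of the restriction of $X$ to $\Sm_k$. We have to show that $\E$ inverts $X'\to X$.

For a presheaf $\X$ on $\Sch_k$, define $\X^\flat(S)=\colim_n\X(S^{(p^{-n})})$, using the relative Frobenius maps. This functor preserves colimits. It takes a scheme $X$ to $\colim_n X^{(p^n)}$, a colimit along universal homeomorphisms. So $\E$ inverts $\X\to\X^\flat$ for every $\X$. The stalk of $\X^\flat$ at a henselian valuation ring $O$ is $\X(O_{\mathrm{perf}})$. By Temkin's inseparable local uniformization \cite[Theorem 1.3.2]{Temkin}, the perfect valuation ring $O_{\mathrm{perf}}$ is a filtered colimit of smooth $k$-algebras (see also \cite{AD}). Since $X'$ and $X$ agree on smooth schemes, $(X')^\flat\to X^\flat$ is an equivalence on all cdh stalks. Hence $\E$ inverts it.
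\end{proof}

\section{Two examples}

We show that connectedness cannot be omitted from Theorem \ref{main}(1), and that perfectness cannot be omitted from Theorem \ref{charp}.

Let $C$ be a smooth projective curve with a closed point $c$. Let $X$ be the blow-up of $C\times\P^1$ at $c\times\infty$, with $T$ acting on the second factor in the standard way. Let $Y$ be the closed subset consisting of $C\times 0$ and the strict transform of $c\times\P^1$. Totaro's hypotheses hold, and $U$ is the complement of the strict transform of $C\times\infty$. Let $r$ be a local equation for $c$. The exceptional curve $G$ in $U$ lies in the chart $\{xy=r\}$, where $y$ is the coordinate at $\infty$ on $\P^1$, and there $G=\{y=0\}$.

\begin{example}\label{elliptic}
Let $C$ be an elliptic curve over any field, with origin $c$. Then $U$ is a smooth surface. (The $\A^1$-connected components of such ruled surfaces were studied by Balwe and Sawant \cite{BS}.)

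Define a presheaf $\mathcal D$ on connected smooth schemes $S$. A section is a map $f\colon S\to C$ together with, unless $f$ is the constant map $c$, a divisor supported on $f^{-1}(c)$. Pullback discards the divisor when the map becomes the constant map $c$. This is a Nisnevich sheaf. It is $\A^1$-invariant, because maps $\A^1_S\to C$ factor through $S$, and divisors supported on $\A^1\times f^{-1}(c)$ come from $S$.

For the projection $f\colon U\to C$, the pairs $(f,0)$ and $(f,G)$ are different maps $U\to\mathcal D$. They agree on $Y$, since one component of $Y$ misses $G$ and the other maps to $c$. So $Y\to U$ is not an $\A^1$-homotopy equivalence.
\end{example}

\begin{example}\label{imperfect}
Let $k$ be imperfect of characteristic $p$, and choose $a\in k-k^p$. Take $C=\P^1$, with coordinate $s$, and $r=s^p-a$. No nonempty smooth $k$-scheme maps to $c$. So $Y$ represents the same sheaf on $\Sm_k$ as $C\times 0=\P^1$, and in particular it is $\A^1$-connected.

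The surface $U$ is regular, and it is smooth outside the point $z=\{x=y=0\}$. No map from a smooth scheme to $U$ meets $z$. Indeed, a derivation $\partial$ of $k$ with $\partial a=1$ extends to any local ring of a smooth scheme, and $xy=s^p-a$ gives $x\,\partial y+y\,\partial x=-1$. So $U$ represents the same presheaf as the smooth surface $U-z$.

Now $\Pic(U-z)=\Pic(U)$ has rank $2$, whereas $\Pic(\P^1)$ has rank $1$. On smooth schemes, $\Pic$ is the motivic cohomology group $H^{2,1}$. Therefore $\Sigma^\infty Y_+\to\Sigma^\infty U_+$ is not an isomorphism in $SH(k)$, even rationally.
\end{example}

\begin{thebibliography}{99}

\bibitem{AD} B. Antieau and R. Datta, \emph{Valuation rings are derived splinters}, Math. Z. \textbf{299} (2021).

\bibitem{AM} A. Asok and F. Morel, \emph{Smooth varieties up to $\A^1$-homotopy and algebraic $h$-cobordisms}, Adv. Math. \textbf{227} (2011).

\bibitem{BS} C. Balwe and A. Sawant, \emph{$\A^1$-connected components of ruled surfaces}, Geom. Topol. \textbf{26} (2022).

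\bibitem{BB} A. Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. \textbf{98} (1973).

\bibitem{Braden} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).

\bibitem{Cisinski} D.-C. Cisinski, \emph{Descente par \'eclatements en $K$-th\'eorie invariante par homotopie}, Ann. of Math. \textbf{177} (2013).

\bibitem{CHK} J.-L. Colliot-Th\'el\`ene, R. Hoobler, and B. Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Algebraic $K$-theory (Toronto, 1996), Fields Inst. Commun. \textbf{16}, AMS, 1997.

\bibitem{DG} V. Drinfeld and D. Gaitsgory, \emph{On a theorem of Braden}, Transform. Groups \textbf{19} (2014).

\bibitem{EHIK} E. Elmanto, M. Hoyois, R. Iwasa, and S. Kelly, \emph{Cdh descent, cdarc descent, and Milnor excision}, Math. Ann. \textbf{379} (2021).

\bibitem{EK} E. Elmanto and A. Khan, \emph{Perfection in motivic homotopy theory}, Proc. Lond. Math. Soc. \textbf{120} (2020).

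\bibitem{HR} T. Hausel and F. Rodriguez-Villegas, \emph{Cohomology of large semiprojective hyperk\"ahler varieties}, Ast\'erisque \textbf{370} (2015).

\bibitem{HoyoisMGL} M. Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015).

\bibitem{Hoyois6} M. Hoyois, \emph{The six operations in equivariant motivic homotopy theory}, Adv. Math. \textbf{305} (2017).

\bibitem{HJNTY} M. Hoyois, J. Jelisiejew, D. Nardin, B. Totaro, and M. Yakerson, \emph{The Hilbert scheme of infinite affine space and algebraic $K$-theory}, J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem{Kollar} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton University Press, 2007.

\bibitem{Morel} F. Morel, \emph{The stable $\A^1$-connectivity theorems}, $K$-Theory \textbf{35} (2005).

\bibitem{MV} F. Morel and V. Voevodsky, \emph{$\A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES \textbf{90} (1999).

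\bibitem{Sumihiro} H. Sumihiro, \emph{Equivariant completion II}, J. Math. Kyoto Univ. \textbf{15} (1975).

\bibitem{Temkin} M. Temkin, \emph{Inseparable local uniformization}, J. Algebra \textbf{373} (2013).

\bibitem{Totaro} B. Totaro, \emph{Torus actions, Morse homology, and the Hilbert scheme of points on affine space}, \'Epijournal G\'eom. Alg\'ebrique \textbf{5} (2021), Article 12.

\bibitem{V1} V. Voevodsky, \emph{Homotopy theory of simplicial sheaves in completely decomposable topologies}, J. Pure Appl. Algebra \textbf{214} (2010).

\bibitem{V2} V. Voevodsky, \emph{Unstable motivic homotopy categories in Nisnevich and cdh-topologies}, J. Pure Appl. Algebra \textbf{214} (2010).

\end{thebibliography}

\end{document}
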